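# Minor arcs for primes in very short intervals, and the Hardy–Littlewood conjecture on average

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Vinogradov's minor arc estimate for primes in almost all intervals of length $H$, with cancellation as soon as $H$ exceeds a fixed power of $\log X$. This reduces the prime tuples conjecture for almost all shifts up to $H$ to the distribution of primes in almost all short intervals, whenever $H/\log^4X\to\infty$. Unconditionally, the Hardy–Littlewood and Goldbach asymptotics hold for almost all shifts once $H\ge X^{2/15+\varepsilon}$; the previous exponent was $8/33$. Down to $H\asymp\log^4X$ we obtain the conjectured lower bound for most tuples in a progression of bounded difference.

## 1. Introduction

The model behind Goldston and Yıldırım's paper [GY] is the Hardy–Littlewood conjecture. For distinct integers $\mathbf h=(h_1,\dots,h_k)$ it states that
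$$\pi(X;\mathbf h):=\#\{n\le X:\ n+h_1,\dots,n+h_k\text{ all prime}\}=(\mathfrak S(\mathbf h)+o(1))\frac X{\log^kX}.$$
Here $\mathfrak S(\mathbf h)=\prod_p(1-n_p/p)(1-1/p)^{-k}$, and $n_p$ is the number of classes mod $p$ occupied by $\mathbf h$. We write $\mathfrak S(d)=\mathfrak S((0,d))$.

By Gallagher [Ga], this conjecture on average over $h_i\ll\log X$ would give the Poisson law for prime gaps. The small gap theorems of [GY, GPY, Zh, Ma] bypass the conjecture. We study the averaged conjecture itself: how small can the range $H$ of the shifts be?

### Previous results

- The asymptotic for prime pairs for almost all $h\le H$, and the Goldbach asymptotic for almost all integers in $[X,X+H]$, were proved for $H\ge X^{1/3+\varepsilon}$ by Mikawa [Mi] and Perelli–Pintz [PP]. The best range I know of is $H\ge X^{8/33+\varepsilon}$, due to Matomäki, Radziwiłł and Tao [MRT]. Their exponent is set by the minor arcs, where the available type II estimate needs one variable to be shorter than $H$.
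- Almost all even integers in $[N,N+N^{c}]$ are sums of two primes for $c>11/180$ (Harman [Ha, Ch. 10]). Grimmelt [Gr] lowered this exponent, and R. Li [Li, Thm 6] reached $13/225=0.0577\ldots$.

### New results

Throughout, $X$ is a large integer, $L=\log X$, and $H$ is an integer with $1\le H\le X^{1/2}$. We write $[H]=\{1,\dots,H\}$, $e(t)=e^{2\pi it}$, $\mathbb E$ for an average, and $\|t\|$ for the distance from $t$ to $\mathbb Z$. Put
$$R(\theta)=\min_{q\ge1}\,(q+H\|q\theta\|).$$
Dirichlet's theorem gives $R(\theta)\le2\sqrt H$. The minor arcs are the $\theta$ for which $R(\theta)$ is large.

**Theorem 1.** There is an absolute constant $C$ such that, for all $\theta$ and all $H\le X^{1/2}$,
$$\frac1X\sum_{0\le x<X}\Big|\sum_{x<n\le x+H}\Lambda(n)e(\theta n)\Big|^2\ll\frac{H^2L^C}{R(\theta)}.$$

No lower bound on $H$ is required.

**Theorem 2.** Fix $A,\varepsilon>0$ and let $H\ge X^{2/15+\varepsilon}$. For all but $O(HL^{-A})$ integers $h\in[H]$,
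$$\sum_{n\le X}\Lambda(n)\Lambda(n+h)=\mathfrak S(h)X+O(XL^{-A}),$$
$$\sum_{n+n'=X+h}\Lambda(n)\Lambda(n')=\mathfrak S(X+h)X+O(XL^{-A}).$$

As noted in [MRT], the first assertion implies the prime number theorem in almost all intervals of length $H$. So $2/15$ cannot be lowered without improving the theorem of Guth and Maynard [GM].

The next theorem shows that primes in short progressions are the only obstruction, down to $H\asymp L^4$. Let $\vartheta(n)=L$ if $n$ is a prime in $(\sqrt X,X]$, and $\vartheta(n)=0$ otherwise. For finitely supported $f$ on $\mathbb Z$, put
$$\langle f\rangle=\frac1X\sum_nf(n),\qquad T(f;\mathbf h)=\Big\langle\prod_if(\cdot+h_i)\Big\rangle,\qquad \mathsf A_{W,J}f(n)=\mathbb E_{j\in[J]}f(n+Wj).$$
Thus $T(\vartheta;\mathbf h)=\pi(X;\mathbf h)L^k/X+o(1)$ for $\mathbf h\in[H]^k$.

**Theorem 3.** For $k\ge2$ and $\varepsilon>0$ there is $w$ with the following property. If $X\ge w$, $H\ge wL^4$, $w!\mid W$ and $1\le J\le H/(wW)$, then
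$$\mathbb E_{\mathbf h\in[H]^k}\,|T(\vartheta;\mathbf h)-T(\mathsf A_{W,J}\vartheta;\mathbf h)|^2\le\varepsilon .$$

**Theorem 4.** Fix $k\ge2$ and $0<\varepsilon<1$.

(a) If $H\ge X^{2/15+\varepsilon}$, then $\pi(X;\mathbf h)=(\mathfrak S(\mathbf h)+o(1))X/L^k$ for all but $o(H^k)$ tuples $\mathbf h\in[H]^k$.

(b) If $H\ge X^{1/15+\varepsilon}$, then $\pi(X;\mathbf h)\gg_{k,\varepsilon}\mathfrak S(\mathbf h)X/L^k$ for all but $o(H^k)$ tuples $\mathbf h\in[H]^k$.

(c) There is $C=C(k,\varepsilon)$ with the following property. If $X\ge C$ and $H\ge CL^4$, there is a progression $\mathcal P=\{W,2W,\dots,JW\}\subset[H]$ with $J\ge H/C$ such that
$$\pi(X;\mathbf h)\ge(1-\varepsilon)\,\mathfrak S(\mathbf h)X/L^k>0$$
for all but $\varepsilon J^k$ tuples $\mathbf h\in\mathcal P^k$. The progression may depend on $X$ and $H$.

**Theorem 5.** Fix a small $\varepsilon>0$. As $N\to\infty$, a proportion $1-o(1)$ of the even integers in $[N,N+N^{17/450+\varepsilon}]$ are sums of two primes. Here $17/450=0.0377\ldots$.

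All of these results are unconditional. They say nothing about any individual shift, and they do not reach Gallagher's range $H\asymp\log X$.

### The method

The mean square of a type II sum runs over quadruples with $mn'-m'n$ small. We pair $m$ with $n$, rather than with its cofactor $n'$. The difference $mn'-m'n$ is then the determinant of two lattice points in a thin sector. On such a sector the kernel $e(\theta\det)$ is essentially a finite Fourier transform. Its unitarity gives cancellation, however long the variables are compared with $H$.

I recall the determinant viewpoint from OpenAI's 2026 work on the prime factors of $p-1$; see also Lichtman [Lic]. There it is combined with auxiliary small prime factors, which are not used here. The estimate on a sector is a form of the Bombieri–Iwaniec double large sieve [BI].

## 2. Standard tools

The letter $C$ denotes a constant that may change from line to line.

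### 2.1 Fourier analysis

Define a seminorm by
$$\|f\|_\theta^2=\frac1X\sum_{0\le x<X}\big|\mathbb E_{h\in[H]}f(x+h)e(\theta h)\big|^2 .$$
Trivially,
$$\|f\|_\theta^2\le\frac1X\sum_{1\le n<X+H}|f(n)|^2.\tag{2.1}$$

For real, finitely supported $f$, let $\hat f(\theta)=\sum f(n)e(\theta n)$. For $j$ mod $H$, let $I_j$ be the arc of length $1/H$ centred at $j/H$, and put $s_j(f)=X^{-1}\int_{I_j}|\hat f|^2$. Then $\sum_js_j(f)=\langle f^2\rangle$.

The kernel $\mathcal K(t)=|\mathbb E_{h\in[H]}e(ht)|^2$ is $\ll(1+H\|t\|)^{-2}$, and is $\gg1$ on $I_0$. If $f$ is supported in $[H,X]$, Parseval's identity gives $X\|f\|^2_\theta=\int_0^1|\hat f(t)|^2\mathcal K(\theta-t)\,dt$. Hence for such $f$,
$$s_j(f)\ll\|f\|_{j/H}^2.\tag{2.2}$$

For any $f,g$, Fourier expansion followed by Cauchy–Schwarz on each arc gives
$$\mathbb E_{h,h'\in[H]}\langle f(\cdot+h)g(\cdot+h')\rangle^2\le X^{-2}\iint|\hat f\hat g(t)|\,|\hat f\hat g(t')|\,\mathcal K(t-t')\,dt\,dt'\ll\sum_js_j(f)s_j(g).\tag{2.3}$$
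By translating $g$, the same bound holds for the mean of $\langle f(\cdot+d)g\rangle^2$ over any $H$ consecutive integers $d$.

### 2.2 Sieve bounds

We use the upper bound sieve and the fundamental lemma [FI]. For distinct $h_i$, put $\mathcal D=\prod_{i<j}|h_i-h_j|$. Then $\mathfrak S(\mathbf h)\le(\mathcal D/\varphi(\mathcal D))^{k-1}$, and this majorant has bounded moments of every order over $[H]^k$. Averages involving $\mathfrak S$ always omit tuples with repeated entries.

Let $\nu_W(n)=\frac W{\varphi(W)}1_{(n,W)=1}$. The mean value of $\prod_i\nu_W(n+h_i)$ is $\mathfrak S_W(\mathbf h)$, the part of the singular series with $p\mid W$. For $W=w!$ with $w>2k$,
$$\mathfrak S=\mathfrak S_W\exp\Big(O_k\Big(\frac1w+\sum_{p\mid\mathcal D,\ p>w}\frac1p\Big)\Big).$$
The exponent has mean $O_k(1/w)$, and $\mathfrak S_W$ has the same majorant as $\mathfrak S$. Hence, uniformly in $H$,
$$\mathbb E_{\mathbf h\in[H]^k}|\mathfrak S(\mathbf h)-\mathfrak S_{w!}(\mathbf h)|\to0\qquad(w\to\infty).\tag{2.4}$$

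Fix $0<\eta\le1/10$. Let $\rho$ be the indicator function of the *rough* numbers: the integers $n>1$ with no prime factor $\le X^\eta$. Put $F=L\rho1_{[1,2X]}$, so that $\vartheta\le F$. The sieve gives $T(F;\mathbf h)\ll_{k,\eta}\mathfrak S(\mathbf h)$ for distinct $h_i\in[X]$. Each repeated entry costs a factor $L$. Grouping tuples by their repetitions, we obtain
$$\mathbb E_{\mathbf h\in[H']^k}T(F;\mathbf h)^2\ll_{k,\eta}1\qquad(L^2\le H'\le X),\tag{2.5}$$
$$\langle(\mathsf A_{W,J}F)^k\rangle\ll_{k,\eta}(W/\varphi(W))^{k-1}\qquad(L\le J\le X/W).\tag{2.6}$$

### 2.3 Primes in short progressions

The following three results are used only for Theorems 2, 4(a), 4(b) and 5. Fix $A,\varepsilon>0$.

**(P1)** Uniformly for $q\le L^A$, all $b$, and $X^{2/15+\varepsilon}\le t\le X^{1/2}$,
$$\sum_{0\le x<X}\Big|\sum_{\substack{x<n\le x+t\\ n\equiv b\ (q)}}\Lambda(n)-\frac{t\,1_{(b,q)=1}}{\varphi(q)}\Big|^2\ll t^2XL^{-A}.$$

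For $q=1$ this is due to Guth and Maynard [GM]. For general $q$, Chen, Gupta and Li [CGL, Thm 1.2] prove
$$\sum_{\chi\bmod q}N(\sigma,T,\chi)\le(qT)^{o(1)}\big(q^{7(1-\sigma)/3}T^{2(1-\sigma)}+(qT)^{30(1-\sigma)/13}\big).$$
For $\sigma\ge13/15$ use instead the bound $(qT)^{2(1-\sigma)/\sigma}\log^{14}(qT)$ of [Mo, Thm 12.1]. Together these give $N(\sigma,T,\chi)\ll T^{(30/13+\varepsilon)(1-\sigma)}L^{O_A(1)}$ for $q\le L^A$ and $T\le X$. Then (P1) follows from the explicit formula, the Vinogradov–Korobov zero-free region and Siegel's theorem. This standard deduction is written out in [Ko, §2].

**(P2)** [Ko, Thm 1.3] There is $c_0=c_0(\varepsilon)>0$ with the following property. Fix $W$, and let $X^{1/15+\varepsilon}\le t\le X$. For all but $O(XL^{-A})$ integers $x\le X$, every reduced class $b$ mod $W$ satisfies
$$\sum_{x<p\le x+t,\ p\equiv b\,(W)}\log p\ge c_0t/\varphi(W).$$

**(P3)** [GM; CGL, Cor. 1.4] Fix $W$, and let $N^{17/30+\varepsilon}\le t\le N^{3/4}$. Each reduced class mod $W$ contains $(1+o(1))\,t/(\varphi(W)\log N)$ primes in $[N-t,N)$.

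## 3. The bilinear estimate

Let $q$ attain the minimum defining $R=R(\theta)$. Write $\theta=a/q+\lambda$, where $a$ is an integer nearest to $q\theta$. Minimality forces $(a,q)=1$, and
$$R=qK,\qquad K=1+H|\lambda|.$$

**Lemma 3.1.** Let $\alpha,\beta$ be supported in $[M,2M)$ and $[N,2N)$ respectively, with $MN\ge2H$. Then their Dirichlet convolution satisfies
$$\|\alpha*\beta\|_\theta^2\ll\frac{R\,\mathcal N}{HX}.$$
Here $\mathcal N$ is the sum of $|\alpha_m\alpha_{m'}\beta_n\beta_{n'}|$ over the quadruples satisfying
$$m\equiv m',\ \ n\equiv n'\pmod q,\qquad|m-m'|\ll\frac MK,\quad|n-n'|\ll\frac NK,\quad|mn'-m'n|\ll\frac HK,\tag{3.1}$$
with suitable absolute implied constants.

*Proof.* **Step 1: multiplicative windows** (as in Saffari–Vaughan [SV]). Put $Y=MN$ and $S(x)=\sum_{\ell\le x}(\alpha*\beta)(\ell)e(\theta\ell)$. Then
$$XH^2\|\alpha*\beta\|_\theta^2\le I:=\int_{Y/2}^{4Y}|S(x+H)-S(x)|^2\,dx.$$
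Compare both $S(x)$ and $S(x+H)$ with $S(x+v)$, and average over $v\in[2H,3H]$. This gives
$$I\ll\frac1H\int_{Y/2}^{5Y}\int_H^{3H}|S(x+v)-S(x)|^2\,dv\,dx.$$
Substituting $x+v=xe^\Delta$, we get
$$I\ll Y\sup_{\Delta\asymp H/Y}\mathcal J(\Delta),\qquad\mathcal J(\Delta)=\int_0^\infty|S(xe^\Delta)-S(x)|^2\frac{dx}x.$$
It therefore suffices to prove $\mathcal J(\Delta)\ll R\Delta\mathcal N$.

**Step 2: from products to ratios.** For $z=(m,n)$ and $z'=(m',n')$, put $\psi(z)=\alpha_m\overline{\beta_n}$ and $D=mn'-m'n$. Expand the square in $\mathcal J$, naming the two products $mn'$ and $m'n$:
$$\mathcal J(\Delta)=\sum_{z,z'}\psi(z)\overline{\psi(z')}\,e(\theta D)\Big(\Delta-\Big|\log\frac{mn'}{m'n}\Big|\Big)_+ .$$
Since $mn'/(m'n)=(m/n)/(m'/n')$, this is exactly
$$\mathcal J(\Delta)=\int_0^\infty\sum_{z,z'\in\mathcal C(\xi)}\psi(z)\overline{\psi(z')}\,e(\theta D)\,\frac{d\xi}\xi,\tag{3.2}$$
where $\mathcal C(\xi)$ is the set of lattice points of $[M,2M)\times[N,2N)$ with $\xi<m/n\le\xi e^\Delta$.

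**Step 3: one sector.** On $\mathcal C(\xi)$ use the coordinates
$$s=\frac{m-\xi n}{2M\Delta},\qquad t=\frac n{2N},$$
both of which lie in $(0,1)$. Then $D=4Y\Delta(st'-s't)$.

Put $\kappa=4Y\Delta\lambda$ and $K_0=\lfloor|\kappa|\rfloor+1$. Thus $K_0\asymp K$, and $|\kappa\mp K_0|\le1$ for a suitable sign. Let $i=\lfloor K_0s\rfloor$ and $j=\lfloor K_0t\rfloor$. With braces denoting fractional parts,
$$K_0st'=\frac{ij'}{K_0}+\frac i{K_0}\{K_0t'\}+\{K_0s\}\,t'.$$
Consequently
$$\theta D=\frac{a(mn'-m'n)}q\pm\frac{ij'-i'j}{K_0}+\sum_{l=1}^6a_l(z)b_l(z'),\qquad|a_l|,|b_l|\le1.$$
By Taylor expansion, $e(\sum_la_l(z)b_l(z'))$ is a linear combination of products $u(z)v(z')$ with $|u|,|v|\le1$. The absolute values of the coefficients sum to at most $e^{12\pi}$.

Partition $\mathcal C(\xi)$ into *cells* according to the label $(m\bmod q,\ n\bmod q,\ i,\ j)$. There are $(qK_0)^2$ labels. Consider the matrix indexed by labels with entries
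$$e\Big(\frac{a(mn'-m'n)}q\pm\frac{ij'-i'j}{K_0}\Big).$$
Its entries have modulus 1, and its rows are orthogonal because $(a,q)=1$. Its operator norm is therefore $qK_0\ll R$. Applying this to each product $u(z)v(z')$ gives
$$\Big|\sum_{z,z'\in\mathcal C(\xi)}\psi(z)\overline{\psi(z')}e(\theta D)\Big|\ll R\sum_{\text{cells}}\Big(\sum_{z\in\text{cell}}|\psi(z)|\Big)^2.$$

Two points in the same cell have $|s-s'|,|t-t'|\ll1/K$. Since $\xi\le2M/N$ and $\Delta\ll1$, they satisfy (3.1). A given pair lies in $\mathcal C(\xi)$ only for a set of $\xi$ of $d\xi/\xi$-measure at most $\Delta$. So (3.2) gives $\mathcal J(\Delta)\ll R\Delta\mathcal N$. ∎

## 4. Proofs of Theorems 1 and 2

Let $\tau$ be the divisor function.

**Lemma 4.1.** Let $\alpha,\beta$ be supported in $[M,2M)$ and $[N,2N)$, with $M,N\ge1$, $MN\le2X$ and $|\alpha|,|\beta|\ll L\tau$. Then
$$\|\alpha*\beta\|_\theta^2\ll L^C\Big(\frac1R+\frac{M+N}X\Big).$$

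*Proof.* If $MN<2H$, use (2.1). Otherwise we bound $\mathcal N$. By symmetry, its weight may be replaced by $|\alpha_m\beta_n|^2$. Write $m'=m+qr$ and $n'=n+qs$. Then
$$r\ll M/R,\qquad s\ll N/R,\qquad ms-nr\ll H/R.$$
If $r=0$, there are $O(1+H/(RM))$ choices of $s$ for each $(m,n)$. If $s=0$, there are $O(1+H/(RN))$ choices of $r$.

If $rs\ne0$, then $b=m|s|$ and $b'=n|r|$ are positive integers of size $O(MN/R)$ with $b-b'\ll H/R$. These terms contribute
$$\ll L^4\sum_{b,b'}\tau(b)^3\tau(b')^3\ll L^4\frac HR\sum_b\tau(b)^6\ll L^C\frac{MNH}{R^2}.$$
Since $R^2\le4H$, altogether
$$\mathcal N\ll L^C\frac{MNH}R\Big(\frac1R+\frac1M+\frac1N\Big).$$
Now apply Lemma 3.1. ∎

**Proof of Theorem 1.** We may assume $R\ge6$. Put $U=R/3$ and $c=\mu_{\le U}*\Lambda_{\le U}$. Vaughan's identity reads
$$\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log-c_{\le U}*1-c_{>U}*1+\mu_{>U}*(\Lambda_{>U}*1).$$
The first term is negligible by (2.1).

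Split the last two terms into $O(L^2)$ dyadic pieces with $MN\le2X$. Each piece has $M+N\ll X/U$; for $c_{>U}*1$ this uses $M\le U^2$ and $U^3\le X$. By Lemma 4.1 the squared seminorm of each piece is $O(L^C/R)$.

For $1\le d\le U$ we have $H\|d\theta\|\ge R-d\ge2R/3$. So the points $d\theta$ with $0\le d\le U$ are $2R/(3H)$-separated mod 1, and
$$\sum_{1\le d\le U}\|d\theta\|^{-1}\ll HL/R.$$
Summing geometric series, with partial summation for the logarithm, shows that the second and third terms have seminorm $O(L^2/R)$. ∎

**Proof of Theorem 2.** Let $Q=L^B$ with $B$ large. Let $c_r$ be the Ramanujan sum, and put $\Lambda^\sharp=\sum_{r\le Q}\mu(r)c_r/\varphi(r)$. We claim that
$$\|\Lambda-\Lambda^\sharp\|_\theta^2\ll L^C/Q\quad\text{for all }\theta,\tag{4.1}$$
with $C$ independent of $B$.

Suppose $R(\theta)>Q$. Theorem 1 handles $\Lambda$. A frequency $b/r$ of $\Lambda^\sharp$ contributes to the seminorm
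$$\ll\varphi(r)^{-1}(1+H\|\theta+b/r\|)^{-1}\ll L/R(\theta).$$
At most one frequency has $\|\theta+b/r\|<1/(2Q^2)$, and the others contribute $O(Q^3/H)$ in total. This proves (4.1) in this case.

Suppose $R(\theta)=qK\le Q$. The sum of $\Lambda^\sharp$ over $n\equiv b\pmod q$ in an interval of length $t$ is $t1_{(b,q)=1}/\varphi(q)+O(Q^2)$; the main term comes from $r\mid q$. Split into classes mod $q$ and remove $e(\lambda h)$ by partial summation. This costs a factor $O(Q)$ in the seminorm. Now use (P1) for $t\ge X^{2/15+\varepsilon/2}$ and the trivial bound for smaller $t$. This proves (4.1).

Restrict $\Lambda$ and $\Lambda^\sharp$ to $(\sqrt X,X]$. This has a negligible effect on (4.1) and on both sums in the theorem. The restricted functions, and their reflections under $n\mapsto X-n$, have mean square $O(L^2)$. By (2.2), (2.3) and (4.1), we may replace each $\Lambda$ in either sum by $\Lambda^\sharp$. The error has mean square $O(X^2L^C/Q)$ over $h\in[H]$.

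By orthogonality, the resulting sums equal
$$X\sum_{r\le Q}\frac{\mu^2(r)c_r(d)}{\varphi(r)^2}+O(X^{2/3}),$$
with $d=h$ and $d=X+h$ respectively. The series differs from $\mathfrak S(d)$ by $O(\tau(d)L/Q)$. In both ranges $\tau(d)$ has mean $O(L)$, by Shiu's bound [Sh]. Taking $B$ large and applying Markov's inequality completes the proof. ∎

## 5. Removing the logarithms

Theorem 3 needs cancellation when $R(\theta)$ is only a large constant.

**Proposition 5.1.** For each $\varepsilon>0$ there is $R_0$ such that $\|\vartheta\|_\theta\le\varepsilon$ whenever $X\ge R_0$, $H\ge R_0L^4$ and $R(\theta)\ge R_0$.

*Proof.* We will choose $\eta$ small, then $\gamma<\eta$ small, then $R_0$ large. Terms $o(1)$ tend to zero as $X\to\infty$ with $\eta,\gamma$ fixed.

At primes in $[X/L^3,X]$ we have $|\vartheta-\Lambda|\ll F\log L/L$. So (2.1) and (2.6) give $\|\vartheta-\Lambda\|_\theta=o(1)$. By Theorem 1 we may therefore assume $R\le L^{C}$.

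We use an identity of Ramaré's type. Let $\alpha$ be the restriction of $\rho$ to the primes. Let $\beta=\rho/(1+\Omega)$, where $\Omega$ counts prime factors with multiplicity. Then $0\le\alpha*\beta\le\rho$. Moreover $\alpha*\beta$ vanishes at primes and equals 1 at squarefree rough composites. By (2.1),
$$\|\vartheta\|_\theta\le\|L\rho\|_\theta+\|L\,\alpha*\beta\|_\theta+o(1).$$

**The rough numbers.** For distinct $h,h'\in[H]$, the fundamental lemma gives
$$\frac1X\sum_{0\le x<X}\rho(x+h)\rho(x+h')=\big(1+O(e^{-1/(2\eta)})\big)\,\Pi^2\sum_{r\mid h-h'}b_r+O(X^{-1/3}).$$
Here $\Pi=\prod_{p\le X^\eta}(1-1/p)\ll(\eta L)^{-1}$. The divisor sum is the singular series truncated to $p\le X^\eta$. Its coefficients are supported on squarefree $r$ and satisfy
$$0\le b_r\le2\prod_{p\mid r,\ p>2}(p-2)^{-1}\ll r^{-1/2}.$$
For fixed $h$, the sum of $e(\theta(h-h'))$ over $h'\ne h$ with $r\mid h-h'$ is
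$$\ll\min(H/r,\ \|r\theta\|^{-1})\ll H/\max(r,R).$$
The diagonal $h=h'$ contributes $O(L^2/H)$ to $\|L\rho\|_\theta^2$. Summing over $r$, we obtain
$$\|L\rho\|_\theta^2\ll\eta^{-2}\big(e^{-1/(2\eta)}+R^{-1/2}\big)+o(1),\tag{5.1}$$
with an absolute implied constant.

Next split $\alpha*\beta$ into pieces $\alpha_M*\beta_N$, where $M,N\ge X^\eta/2$ are powers of two and $MN\le2X$. The pieces with $MN\le X^{3/4}$ contribute $o(1)$ by (2.1). We divide the rest into two groups.

**Balanced pieces.** Let $G$ be $L$ times the sum of the pieces with $X^{-\gamma}<M/N<X^\gamma$, restricted to $[1,2X]$. Then $0\le G\le F$. Also $\langle G\rangle\ll_\eta\gamma+o(1)$, because $[M,2M)$ contains $O_\eta(M/L)$ rough numbers. By Cauchy–Schwarz and (2.6),
$$\|G\|_\theta^2\le\langle(\mathsf A_{1,H}G)^2\rangle\le\langle G\rangle^{1/2}\langle(\mathsf A_{1,H}F)^3\rangle^{1/2}\ll_\eta\gamma^{1/2}+o(1).\tag{5.2}$$

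**Unbalanced pieces.** Implied constants may now depend on $\eta$ and $\gamma$. We count the quadruples of rough numbers satisfying (3.1). By symmetry, assume $N\ge MX^\gamma$.

There are $O(MN/L^2)$ quadruples with $D=mn'-m'n=0$, since $mn'$ has $O(1)$ divisors.

Suppose $D\neq0$. There are $O(M/L)$ choices of $m$. Since $R\le L^C$, the sieve gives $O(M/(K\varphi(q)L))$ choices of $m'$. Put $g=(m,m')$, which is coprime to $q$. Then $D=qgj$ with $0<|j|\ll H/(Rg)$.

For given $j$, the solutions have the form
$$(n,n')=(n_0+lm/g,\ \ n_0'+lm'/g),$$
with $l$ in an interval of length $Ng/M\ge X^\gamma$. Modulo a prime $p\le X^\gamma$, each of these two forms has one root, and the roots are distinct unless $p\mid qj$. So the number of $l$ for which both values are rough is
$$\ll\frac{Ng}{ML^2}\cdot\frac q{\varphi(q)}\cdot\frac{|j|}{\varphi(|j|)}.$$
Summing over $j$, $m'$ and $m$ gives
$$\mathcal N\ll\frac{MN}{L^2}+\frac{MNH}{L^4R^2}\Big(\frac q{\varphi(q)}\Big)^2.$$
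By Lemma 3.1 and $R\le2\sqrt H$,
$$\|L\,\alpha_M*\beta_N\|_\theta^2\ll\frac{MN}{XL^2}\Big(\frac{L^2}{\sqrt H}+R^{-1/2}\Big)\ll\frac{MN}{XL^2}R_0^{-1/2}.$$
There are $O(L)$ pieces for each value of $MN$. By the triangle inequality, the unbalanced pieces have total seminorm $O_{\eta,\gamma}(R_0^{-1/4})$. Together with (5.1) and (5.2), this proves the proposition. ∎

## 6. A restriction estimate and the proof of Theorem 3

We have $\sum_js_j(\vartheta)\asymp L$, so a small bound on each arc is not enough by itself. The next lemma is a short-interval version of the restriction estimates of Bourgain and Green–Tao (see [GT]). Its majorant is the divisor sum of [GY].

**Lemma 6.1.** If $H\ge L^4$, then $\sum_js_j(\vartheta)^{7/4}\ll1$.

*Proof.* **The majorant.** Put $y=X^{1/10}$ and
$$\Lambda_y(n)=\sum_{d\mid n,\ d\le y}\mu(d)\log(y/d),\qquad\Phi=\Lambda_y^2/\log y.$$
Then $\vartheta\le10\Phi$. Since $1_{d\mid n}=d^{-1}\sum_{r\mid d}c_r(n)$,
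$$\Lambda_y=\sum_{r\le y}\frac{\mu(r)c_r}r\sum_{\substack{d\le y/r\\ (d,r)=1}}\frac{\mu(d)}d\log\frac y{rd}.$$
The inner sum is $O(r/\varphi(r))$. Indeed, it equals $\sum_{l\mid r^\infty}l^{-1}m(y/(rl))$, where $m(x)=\sum_{d\le x}\mu(d)d^{-1}\log(x/d)$ is bounded.

Square the expansion, using multiplicativity and the identity $c_p^2=(p-1)+(p-2)c_p$. This gives $\Phi=\sum_{r\le y^2}w_rc_r$, where $r$ is squarefree and
$$|w_r|\ll\frac1{\log y}\prod_{p\le y}\Big(1+\frac1{p-1}\Big)\prod_{p\mid r}\frac3{p-1}\ll\prod_{p\mid r}\frac3{p-1}.$$
The mean value of $\Lambda_y^4$ is $O(\log^3y)$, by [GY, (7.34)]. Parseval's identity therefore gives $\sum_r\varphi(r)w_r^2\ll L$.

Let $E$ be a set of $B\le L^2$ indices $j$. Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ consists of the terms with $r\le B^4$. Using $|c_r(n)|=\varphi((r,n))$ and averaging each term over its period, we get
$$\frac1X\sum_{n\le2X}\Phi_0(n)^4\ll\prod_{p\le B^4}\big(1+O(1/p)\big)\ll(\log2B)^C.$$
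The frequencies of $\Phi_1$ are $X^{-2/5}$-separated. By the large sieve, for every $\theta$,
$$\|\Phi_1\|_\theta^2\ll\sum_{r>B^4}w_r^2\sum_{b\bmod r}\mathcal K(\theta+b/r)\ll\sum_{r>B^4}w_r^2\Big(1+\frac rH\Big)\ll B^{-2}+\frac{L\log L}H\ll B^{-4/3}.$$

**Duality.** For each $x$ there is a function $v(h)=\sum_{j\in E}v_je(jh/H)$, with $\sum|v_j|^2=1$, such that
$$\sum_{j\in E}|\mathbb E_h\vartheta(x+h)e(jh/H)|^2=|\mathbb E_h\vartheta(x+h)v(h)|^2\ll\mathbb E_h\vartheta(x+h)\cdot\mathbb E_h\Phi(x+h)|v(h)|^2.$$
We have $\mathbb E_h|v|^2=1$ and $|v|^2\le B$. Apply Hölder's inequality to $\Phi_0$, and Cauchy–Schwarz in $(j,j')$ to $\Phi_1$. The last factor is then at most
$$B^{1/4}\big(\mathbb E_h\Phi_0(x+h)^4\big)^{1/4}+\Big(\sum_{j,j'\in E}\big|\mathbb E_h\Phi_1(x+h)e((j-j')h/H)\big|^2\Big)^{1/2}.$$
Average over $x$, using Cauchy–Schwarz, (2.6) and (2.2). This gives
$$\sum_{j\in E}s_j(\vartheta)\ll B^{1/4}(\log2B)^C+B\cdot B^{-2/3}\ll B^{1/3}.$$

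So for $B\le L^2$, the $B$-th largest $s_j(\vartheta)$ is $O(B^{-2/3})$. These terms contribute $O(\sum B^{-7/6})=O(1)$ to the sum in the lemma. The remaining $s_j(\vartheta)$ are each $O(L^{-4/3})$ and have sum $O(L)$. They also contribute $O(1)$. ∎

**Proof of Theorem 3.** Write $\mathsf A=\mathsf A_{W,J}$ and $f=\vartheta-\mathsf A\vartheta$. Then
$$\hat f(\theta)=\big(1-\mathbb E_{l\in[J]}e(-Wl\theta)\big)\hat\vartheta(\theta),$$
so $s_j(f)\le4s_j(\vartheta)$. Take $R_0$ from Proposition 5.1 for a small $\varepsilon_1$, and let $w\ge R_0$.

If $R(j/H)\ge R_0$, then $s_j(f)\ll\varepsilon_1^2$ by (2.2). Otherwise some $q\le R_0$ has $\|qj/H\|\le R_0/H$. Since $q\mid W$, we have $\|W\theta\|\le2WR_0/H$ on $I_j$. The multiplier is then $O(R_0/w)$ on $I_j$, so $s_j(f)\ll(R_0/w)^2$.

Thus $\max_js_j(f)\to0$ as $w\to\infty$, uniformly in the other parameters. By Lemma 6.1, $\sum_js_j(f)^2\to0$ as well.

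We finish with a Cauchy–Schwarz argument in the spirit of [MRT2]. For real $g$, put $C_g(x,x')=\mathbb E_{h\in[H]}g(x+h)g(x'+h)$. Give each point of $\mathbb Z^2$ mass $X^{-2}$. Expanding the square gives
$$\mathbb E_{\mathbf h\in[H]^l}\Big\langle\prod_{i=1}^lg_i(\cdot+h_i)\Big\rangle^2=\int\prod_{i=1}^lC_{g_i}.\tag{6.1}$$
By (6.1) and (2.3),
$$\|C_f\|_{L^2}^2\ll\sum_js_j(f)^2\to0\qquad(w\to\infty).\tag{6.2}$$

By (6.1) and (2.5), $\|C_\vartheta\|_{L^l}\ll_l1$. The same holds for $C_{\mathsf A\vartheta}$ by convexity, because $T(\mathsf A\vartheta;\mathbf h)$ is an average of values $T(\vartheta;\mathbf h+W\mathbf j)$ with $\mathbf h+W\mathbf j\in[2H]^l$.

Now telescope $T(\vartheta;\mathbf h)-T(\mathsf A\vartheta;\mathbf h)$ into $k$ correlations. Each has one factor $f$ and $k-1$ factors equal to $\vartheta$ or $\mathsf A\vartheta$. By (6.1) and Hölder's inequality, each has mean square $O_k(\|C_f\|_{L^2})$. The theorem follows from (6.2). ∎

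## 7. Proofs of Theorems 4(a), 4(b) and 5

Fix a large $w$. Put $W=w!$, $J=\lfloor H/(wW)\rfloor$ and $\mathsf A=\mathsf A_{W,J}$. We let $X\to\infty$ first and $w\to\infty$ afterwards.

**Theorem 4(a).** By (P1), $\mathsf A\vartheta(n)=\nu_W(n)+o(1)$ for all but $o(X)$ integers $n\le X$. The exceptional integers are negligible by (2.6) and Hölder's inequality. So $T(\mathsf A\vartheta;\mathbf h)=\mathfrak S_W(\mathbf h)+o(1)$, uniformly in $\mathbf h$. Theorem 3 and (2.4) now give
$$\mathbb E_{\mathbf h}|T(\vartheta;\mathbf h)-\mathfrak S(\mathbf h)|\to0.$$
This proves (a). ∎

**Theorem 4(b).** By (P2),
$$\mathsf A\vartheta(n)\ge c_0\nu_W(n)\quad\text{for all but }O(X/L^2)\text{ integers }n\in[-H,X+H],\tag{7.1}$$
where $c_0$ does not depend on $w$. Hence $T(\mathsf A\vartheta;\mathbf h)\ge c_0^k\mathfrak S_W(\mathbf h)-o(1)$. Theorem 3 and (2.4) give
$$\mathbb E_{\mathbf h}\big(c_0^k\mathfrak S(\mathbf h)-T(\vartheta;\mathbf h)\big)_+\to0.$$
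This suffices, because $\mathfrak S(\mathbf h)$ is either zero or $\gg_k1$. ∎

**Theorem 5.** Take $H=\lfloor N^{17/450+\varepsilon}\rfloor$ and $X=\lceil N^{17/30+\varepsilon}\rceil$. Then $X^{1/15+\varepsilon/2}\le H\le X^{1/2}$, so (7.1) holds.

Let $G(n)=\log N$ if $n\in[X]$ and $N-n$ is prime, and let $G(n)=0$ otherwise. If $\langle\vartheta(\cdot+d)G\rangle>0$, then $N+d$ is a sum of two primes. For $|d|<H$ with $N+d$ even, (7.1) and (P3) give
$$\langle\mathsf A\vartheta(\cdot+d)G\rangle\ge c_0\langle\nu_W(\cdot+d)G\rangle-o(1)=c_0\mathfrak S_W(N+d)-o(1)\ge c_0-o(1).$$

The upper bound sieve gives $\langle G^2\rangle\ll L$, and $\langle G(\cdot+d)G\rangle\ll\mathfrak S(d)$ for $0<|d|<H$. So $\|C_G\|_{L^2}\ll1$ by (6.1). With $f=\vartheta-\mathsf A\vartheta$, (6.1) and (6.2) give
$$\mathbb E_{h,h'\in[H]}\langle f(\cdot+h-h')G\rangle^2\le\|C_f\|_{L^2}\|C_G\|_{L^2}\to0.$$
Thus there are only $o(H^2)$ pairs $(h,h')$ for which $N+h-h'$ is even and not a sum of two primes. Each $d\in[H]$ arises from $H-d$ pairs, so there are only $o(H)$ exceptional $d$. ∎

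## 8. Proof of Theorem 4(c)

No result on primes in short intervals is available in this range. We use positivity and an energy increment argument, as in Szemerédi's regularity lemma. Implied constants depend only on $k$.

Arguing by contradiction, it suffices to prove the following. Given a sequence with $X\to\infty$ and $H/L^4\to\infty$, along some subsequence there are suitable progressions $\mathcal P$ with $|\mathcal P|/H$ bounded below.

**Choosing a scale.** A *scale* is a pair $(W,\delta)$ with $W=w!$, $w>2k$, and $\delta\in(0,1)$ rational. For a scale, put
$$J=\lfloor\delta H/W\rfloor,\qquad\nu=\nu_W,\qquad g=\frac{\varphi(W)}W\mathsf A_{W,J}\vartheta.$$
Then $\mathsf A_{W,J}\vartheta=\nu g$. By (2.6), $\langle\nu g^l\rangle\ll_l1$ for large $X$, with a constant independent of the scale.

Pass to a diagonal subsequence along which the energy $\langle\nu g^2\rangle$ converges for every scale. Let $\mathcal E<\infty$ be the supremum of the limits. Fix a small $\gamma>0$, and fix a scale whose limit exceeds $\mathcal E-\gamma$.

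Partition $\mathbb Z$ into blocks of $Y=WJ$ consecutive integers. Split each block into classes mod $W$, and call the resulting sets *atoms*. On each atom, let $u$ be $\varphi(W)/W$ times the mean of $\vartheta$ over that atom.

The average of $\langle\nu u^2\rangle$ over the $Y$ possible positions of the blocks is exactly $\langle\nu g^2\rangle$. Choose a position with $\langle\nu u^2\rangle\ge\mathcal E-\gamma$. Since $u(n)\le g(n-Y)+g(n)$, we have $\langle\nu u^l\rangle\ll_l1$. Also
$$\langle\nu u\rangle=\langle\vartheta\rangle=1+o(1),\qquad\langle\vartheta u\rangle=\langle\nu u^2\rangle.$$

Our progression is $\mathcal P=\{W,2W,\dots,J_1W\}$ with $J_1=\lfloor\gamma J\rfloor$. Its density in $[H]$ tends to a positive constant.

**A finer scale.** Choose a second scale $(W',\delta')$, with associated $J',\nu',g'$, such that $W\mid W'$ and $\delta'\le\gamma\delta/2$. By Theorem 3 and (2.4), we may take $W'$ so large and $\delta'$ so small that, for large $X$,
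$$\mathbb E_{\mathbf h\in\mathcal P^k}\big(|T(\vartheta;\mathbf h)-T(\nu'g';\mathbf h)|+|\mathfrak S(\mathbf h)-\mathfrak S_{W'}(\mathbf h)|\big)\le\gamma.\tag{8.1}$$

Consider any progression of difference $W$ whose length tends to infinity. By the Chinese remainder theorem:

- the mean of $\nu'$ over it is $(1+o(1))\nu$;
- for $\mathbf h\in\mathcal P^k$, the mean of $\prod_i\nu'(n+h_i)$ over it is $(1+o(1))\mathfrak S_{W'}(\mathbf h)\,\nu$.

In particular $\langle\nu'u^l\rangle=(1+o(1))\langle\nu u^l\rangle$, and the same holds with $u(\cdot+Y)$ on the left.

Let $\mathcal B$ be the set of $n\in[-2X,2X]$ lying among the last $\gamma Y$ elements of their block. For $j\le J'$ we have $u(n+W'j)=u(n)$ unless $n\in\mathcal B$. In that case it equals $u(n)$ or $u(n+Y)$. Hence
$$\langle\nu u^2\rangle=\mathbb E_{j\in[J']}\langle(\vartheta u)(\cdot+W'j)\rangle\le\langle\nu'g'u\rangle+\langle\nu'g'\,u(\cdot+Y)1_{\mathcal B}\rangle.$$
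Since $\langle\nu'1_{\mathcal B}\rangle\ll\gamma$, the last term is $O(\gamma^{1/2})$ by Hölder's inequality. Expanding the square now gives
$$\langle\nu'(g'-u)^2\rangle\le\mathcal E-\langle\nu u^2\rangle+O(\gamma^{1/2})\ll\gamma^{1/2}.\tag{8.2}$$

**Replacing $g'$ by $u$.** Put $\mathsf A_1=\mathsf A_{W,J_1}$ and $V=W/\varphi(W)$. Since $\mathsf A_1\nu'\le2V$, Hölder's inequality gives, for $v\ge0$,
$$\langle(\mathsf A_1(\nu'v))^l\rangle\le(2V)^{l-1}\langle\nu'v^l\rangle.$$
Telescope, and then use Cauchy–Schwarz and (8.2):
$$\mathbb E_{\mathbf h\in\mathcal P^k}|T(\nu'g';\mathbf h)-T(\nu'u;\mathbf h)|\le k\Big\langle\mathsf A_1(\nu'|g'-u|)\,\big(\mathsf A_1(\nu'(g'+u))\big)^{k-1}\Big\rangle\ll V^{k-1}\gamma^{1/4}.\tag{8.3}$$

**Positivity.** For $\mathbf h\in\mathcal P^k$ and $n\notin\mathcal B$, we have $u(n+h_i)=u(n)$ for every $i$. Summing over each atom gives
$$T(\nu'u;\mathbf h)\ge(1-\gamma-o(1))\,\mathfrak S_{W'}(\mathbf h)\,\langle\nu u^k\rangle.$$
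The function $u$ is supported in $[-H,X+H]$, and $\langle\nu u\rangle=1+o(1)$. So $\langle\nu u^k\rangle\ge1-o(1)$ by Hölder's inequality. With (8.1) and (8.3), this yields
$$\mathbb E_{\mathbf h\in\mathcal P^k}\big((1-2\gamma)\mathfrak S(\mathbf h)-T(\vartheta;\mathbf h)\big)_+\ll V^{k-1}\gamma^{1/4}.$$

Every tuple of distinct multiples of $W$ has $\mathfrak S(\mathbf h)\gg V^{k-1}$. For $\gamma$ small in terms of $k$ and $\varepsilon$, Markov's inequality completes the proof. ∎
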